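\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\newcommand{\gap}{\vspace{0.1in}}
\newcommand{\epc}{\hspace{1pc}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dK}{d_{\rm K}}
\newcommand{\tor}[1]{\left\| #1 \right\|_{\mathbb{T}}}

\title{Sparse Covers and Subexponential Schemes for \\
Chance-Constrained Bernoulli Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Weighted sums of independent Bernoulli variables are the random
quantities in many discrete chance-constrained programs.  When the weights are
unrestricted, the available approximation schemes for these programs take time
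exponential in a power of $1/\eps$, where $\eps$ is the error allowed in the
probabilities.  We show that this dependence is unnecessary when the success
probabilities are bounded away from zero and one, and we identify what replaces
it.  The underlying result is that the metric entropy of the laws of weighted
Bernoulli sums, that is, the logarithm of their covering number, is
$2^{\Theta(\sqrt{\log(1/\eps)})}$.  This holds in particular for the class of
all Rademacher sums of unit variance in the L\'evy metric.  The upper bound
combines (a) upper and lower approximations of the indicator function, at a
resolution adapted to the sum; (b) an inverse Littlewood--Offord argument at
that resolution; and (c) a low-degree expansion of the logarithm of the
characteristic function.  For programs with $n$ integer weights of total size
at most $N$ and any number of affine chance constraints, we obtain a
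deterministic algorithm with running time $\exp( 2^{O(\sqrt{\log(nN/\eps)})} )$
times a polynomial in the input length.  Under the Exponential Time Hypothesis
this is optimal up to the constant in the top exponent.  For fault-tolerant
storage allocation, where the weights are real and the threshold may not be
relaxed, we reduce the dependence on the accuracy from $2^{{\rm poly}(1/\eps)}$
to $\exp( 2^{O(\sqrt{\log(1/\eps)})} )$.
\end{abstract}

\section{Introduction}

A chance constraint limits the probability that a decision-dependent random
quantity crosses a threshold.  In a basic discrete model this quantity is a
weighted sum $S_x \triangleq \sum_{i=1}^n x_i X_i$ of independent Bernoulli
variables with $\PP(X_i = 1) = p_i$, and the weights are the decision.  We study
the complexity of the resulting program:
\begin{equation} \label{eq:program}
\begin{array}{ll}
\displaystyle{\operatornamewithlimits{\mbox{\bf minimize}}_{x \, \in \, W_1 \times \cdots \times W_n}}
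& \displaystyle{\sum_{i=1}^n} \, c_i(x_i) \\ [0.2in]
\mbox{\bf subject to} & \displaystyle{\sum_{t=1}^N} \, e_{jt} \,
\PP( \, S_x \geq t \, ) \, \leq \, \zeta_j, \epc j \in [J] \triangleq \{ 1, \cdots, J \},
\end{array}
\end{equation}
where each $W_i$ is an explicitly listed set of nonnegative integers,
$N \geq \max( 2, \sum_i \max W_i )$, all data are rational, and the constraints
are scaled so that $\sum_t | e_{jt} | \leq 1$.  The coefficients $e_{jt}$ may
have either sign; thus these are {\sl affine chance constraints} in the sense of
Cui, Liu, and Pang \cite{CLP}.  To {\sl solve (\ref{eq:program}) to accuracy
$\eps$} is either to return a vector that violates each constraint by at most
$\eps$ and costs no more than any feasible vector, or to report correctly that
the program is infeasible.  A continuous relative of (\ref{eq:program}) is the
{\sl storage allocation problem} \cite{JDPF,LDH}: given $\theta \in (0,1]$,
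\begin{equation} \label{eq:storage}
\displaystyle{\operatornamewithlimits{\mbox{\bf maximize}}_{w \, \in \, \mathbb{R}^n_+}}
\ \PP( \, S_w \geq \theta \, ) \epc \mbox{\bf subject to } \
\sum_{i=1}^n w_i \, \leq \, 1 .
\end{equation}

One line of research on such problems seeks approximation schemes.  It begins
with the work of Kleinberg, Rabani, and Tardos \cite{KRT} and Goel and Indyk
\cite{GI} on the stochastic knapsack problem.  The general methods in
\cite{LD,LY} treat threshold probabilities and expected utilities in time
$n^{{\rm poly}(1/\eps)}$, with a slight relaxation of the threshold.  For
(\ref{eq:storage}), Daskalakis, De, Diakonikolas, Moitra, and Servedio
\cite{DDDMS} obtained additive error $\eps$ at the exact threshold in time
${\rm poly}(n) \, 2^{{\rm poly}(1/\eps)}$, for probabilities $p_i$ bounded away
from zero and one.  A quasi-polynomial dependence on $1/\eps$ is known when the
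items take only a bounded number of values \cite{De}.

\gap

A second line of research asks how many essentially different laws the sums
can have.  The {\sl metric entropy} of a class of laws at scale $\eps$ is the
logarithm of the least number of balls of radius $\eps$ that cover it.  For unit
weights, Daskalakis and Papadimitriou \cite{DP} proved that the entropy in total
variation is $O(\log n)$ plus a polylogarithmic function of $1/\eps$, and
Diakonikolas, Kane, and Stewart \cite{DKS} found its exact order.  The known
extensions grow linearly with the number of distinct weights \cite{DDS} or with
the size of the largest weight \cite{DKS}.  For general weights, rounding then
yields a power of $1/\eps$, and we know of no better bound in the literature.

\gap

The two lines leave the same question: is a power of $1/\eps$ in the exponent
unavoidable for general weights?  We answer it for probabilities bounded away
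from zero and one.  The correct exponent is $2^{\Theta(\sqrt{\log(1/\eps)})}$,
which is smaller than every power of $1/\eps$ and larger than every power of
$\log(1/\eps)$.  Our contributions are threefold.

\gap

\noindent $\bullet$ The entropy: Theorem~\ref{th:cover} gives the upper bound
for integer weights in the Kolmogorov metric, and
Proposition~\ref{pr:family} gives a lower bound of the same form.  For
Rademacher sums of unit variance, with any number of real weights,
Theorem~\ref{th:rademacher} shows that the entropy in the L\'evy metric is
$2^{\Theta(\sqrt{\log(1/\eps)})}$.

\gap

\noindent $\bullet$ Integer weights: apart from a polynomial factor, the time
needed to solve (\ref{eq:program}) to accuracy $\eps$ is
$\exp( 2^{\Theta(\sqrt{\log(nN/\eps)})} )$.  The upper bound is
Theorem~\ref{th:dp}.  The lower bound, Theorem~\ref{th:hard}, assumes the
Exponential Time Hypothesis (ETH).

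\gap

\noindent $\bullet$ Real weights: Theorem~\ref{th:storage} solves
(\ref{eq:storage}) deterministically with additive error $\eps$, at the exact
threshold and budget, in polynomial time multiplied by
$\exp( 2^{O(\sqrt{\log(1/\eps)})} )$.  Our hardness result does not apply to
(\ref{eq:storage}), and we do not decide whether this problem has a fully
polynomial scheme.

\gap

Several of our tools are classical.  The approximations of the indicator
function are those of Selberg \cite{Mont}.  The expansion of the logarithm of the
characteristic function on its effective support is used in \cite{DKS}.  The
anticoncentration estimate from disjoint independent sets of vectors goes back
to Hal\'asz \cite{Halasz} (see also \cite{FJZ}), and the use of dissociated sets
in inverse Littlewood--Offord theory is from Tao and Vu \cite{TV}.  For
(\ref{eq:storage}) we adapt the decomposition of Frank and Tardos \cite{FT} and,
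as in \cite{DDDMS}, use the critical index of Servedio \cite{Servedio}.  The new
structural fact is that, after $2^{O(\sqrt{\log(n/\eps)})}$ summands are set
aside, the phases of all the others on the effective support are uniformly small
and have approximate rank $O(\sqrt{\log(n/\eps)})$.

\gap

Section~\ref{sec:model} states the standing assumption and lists instances of
the model.  Section~\ref{sec:approx} reduces the comparison of two laws to a
range of frequencies.  Section~\ref{sec:entropy} proves the entropy bounds.
Sections~\ref{sec:integer} and \ref{sec:real} treat (\ref{eq:program}) and
(\ref{eq:storage}), respectively, and the last section records what remains
open.

\section{Structure and Sources of the Bernoulli Programs} \label{sec:model}

All upper bounds in the paper rest on one assumption:

\gap

({\bf B}) the variables $X_i \in \{0,1\}$ are independent, and
$\gamma \leq p_i \leq 1 - \gamma$ for a given $\gamma \in (0,1/2]$.

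\gap

\noindent Logarithms are to base 2, and $\eps \in (0,1/2]$.  The letters $C$ and
$c$ and the symbol $O(\bullet)$ involve only absolute positive constants.  The
Kolmogorov distance between the laws of two random variables is
\[
\dK(S,S') \, \triangleq \, \sup_{t \in \mathbb{R}} \,
| \, \PP(S \geq t) - \PP(S' \geq t) \, | .
\]
It does not increase when the same independent variable is added to $S$ and
$S'$.  By the scaling in (\ref{eq:program}), each constraint function is
1-Lipschitz in this distance.  Three kinds of constraints illustrate the model.

\gap

\underline{\bf Overflow probabilities}.  Let $W_i = \{0,w_i\}$, and let
$-c_i(w_i)$ be the profit of item $i$, with $c_i(0) = 0$.  The single constraint
$\PP(S_x \geq t) \leq \zeta$ gives the knapsack problem with on-off items of
\cite{KRT}.

\gap

\underline{\bf Expected utilities}.  For any function $U$ on $\{0, \cdots, N\}$,
summation by parts gives
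\begin{equation} \label{eq:parts}
\EE[ \, U(S_x) \, ] \, = \, U(0) + \sum_{t=1}^N \, [ \, U(t) - U(t-1) \, ] \,
\PP( S_x \geq t ).
\end{equation}
Hence an upper or lower bound on an expected utility is an affine chance
constraint.

\gap

\underline{\bf Stochastic dominance}.  First-order dominance over a benchmark
$S'$ is the system $\PP(S_x \geq t) \geq \PP(S' \geq t)$, with one constraint for
each $t$.

\gap

We write ${\cal S}(n,N)$ for the class of laws of the sums $S_w$ that satisfy
({\bf B}) and have $w \in \mathbb{Z}^n_+$ with $\sum_i w_i \leq N$.  Both the
weights and the probabilities vary in this class.  The next example shows that a
power of $1/\gamma$ cannot be avoided in a bound on its entropy of the kind we
prove.

\begin{example} \label{ex:gamma} \rm
Let $n \geq 2$, $p_i = \gamma = 1/n$, and $w_i \in \{ 2n+2i-1, \, 2n+2i \}$.  Any
two weights add up to more than $4n$.  Thus the atoms of $S_w$ in $[1,4n]$ are
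exactly the $w_i$, and each has mass $n^{-1}(1-1/n)^{n-1} \geq 1/(3n)$.  The
$2^n$ choices of $w$ give laws at pairwise Kolmogorov distance at least
$1/(6n)$.  So the entropy at scale $\gamma/13$ is at least $1/\gamma$.
\hfill $\Box$
\end{example}

\section{Approximations of the Distribution Function} \label{sec:approx}

Fix a sum $S = S_w$ with law in ${\cal S}(n,N)$, and let $M$ be the least power
of two that exceeds $N$.  Put $\chi(a) \triangleq \exp( 2\pi {\rm i} a )$, and
let $\tor{a}$ be the distance from $a$ to the nearest integer.  The {\sl phase}
of item $i$ at the integer frequency $k$ is the number $a_i(k) \in (-1/2,1/2]$
congruent to $k w_i/M$ modulo 1.  Then
\[
\varphi_S(k) \, \triangleq \, \EE[ \, \chi(kS/M) \, ] \, = \,
\prod_{i=1}^n \big( \, 1 - p_i + p_i \, \chi(a_i(k)) \, \big).
\]
Since $| 1-p+p\chi(a) |^2 = 1 - 4p(1-p) \sin^2(\pi a)$ and
$| \sin \pi a | \geq 2 \tor{a}$, assumption ({\bf B}) yields
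\begin{equation} \label{eq:modulus}
| \, 1 - p_i + p_i \, \chi(a) \, | \, \leq \, \exp\big( -4\gamma \tor{a}^2 \big),
\epc \forall \, a \in \mathbb{R}.
\end{equation}

\subsection{Upper and lower approximations of the indicator function}

We use Selberg's polynomials \cite[Chapter~1]{Mont}.  For every arc
$I \subseteq \mathbb{R}/\mathbb{Z}$ and integer $T \geq 1$, there are real
trigonometric polynomials $\psi_{\rm lb}$ and $\psi_{\rm ub}$ of degree at most
$T$ such that
\begin{equation} \label{eq:selberg}
\psi_{\rm lb} \, \leq \, {\bf 1}_I \, \leq \, \psi_{\rm ub} \epc \mbox{and} \epc
\int_0^1 ( \psi_{\rm ub} - {\bf 1}_I ) \, = \,
\int_0^1 ( {\bf 1}_I - \psi_{\rm lb} ) \, = \, \frac{1}{T+1} .
\end{equation}
The expected gap between them is controlled by the concentration of $S$,
\[
Q_S(T) \, \triangleq \, \max_{0 \leq j < T} \, \PP\left( \, \frac{j}{T} \, \leq \,
\frac{S}{M} \, < \, \frac{j+1}{T} \, \right).
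\]
The following is a form of the Erd\H{o}s--Tur\'an inequality.

\begin{lemma} \label{lm:smoothing} \rm
Let $S$ and $S'$ take values in $\{0, \cdots, M-1\}$, let $1 \leq T \leq M$, and
suppose that $| \varphi_S(k) - \varphi_{S'}(k) | \leq \eta$ for all $k \in [T]$.
Then
\[
\dK(S,S') \, \leq \, 8 \, \eta \log M + 15 \, Q_S(T).
\]
If $T = M$, the last term can be omitted.
\end{lemma}

\begin{proof}
For an integer $0 \leq t < M$ take $I = [ \, 0, (t+1/2)/M \, ]$, and put
$\psi \triangleq \psi_{\rm ub} - \psi_{\rm lb} \geq 0$.  On an interval $I'$ of
length $1/T$ we have $\sup_{I'} \psi \leq T \int_{I'} \psi + \int_{I'} |\psi'|$.
Bernstein's inequality \cite[Chapter~X]{Zygmund} gives
$\int_0^1 |\psi'| \leq 2\pi T \int_0^1 \psi$.  Summing over the $T$ intervals in
the definition of $Q_S(T)$, we obtain
\[
\EE[ \, \psi(S/M) \, ] \, \leq \, Q_S(T) \, (1+2\pi) \, \frac{2T}{T+1}
\, \leq \, 15 \, Q_S(T).
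\]
By (\ref{eq:selberg}), the $k$th Fourier coefficient of either polynomial has
modulus at most $1/(\pi|k|) + 1/(T+1) \leq 2/|k|$ for $0 < |k| \leq T$.  So its
expectations at $S/M$ and $S'/M$ differ by at most
$4\eta(1 + \ln T) \leq 8\eta \log M$.  The first claim follows from
\[
\EE[ \psi_{\rm lb}(S'/M) ] - \EE[ \psi_{\rm ub}(S/M) ] \, \leq \,
\PP(S' \leq t) - \PP(S \leq t) \, \leq \,
\EE[ \psi_{\rm ub}(S'/M) ] - \EE[ \psi_{\rm lb}(S/M) ].
\]
If $T = M$, use instead the exact Fourier expansion of the indicator of
$\{0, \cdots, t\}$ on $\mathbb{Z}/M\mathbb{Z}$.  Its $k$th coefficient has modulus
at most $1/(2|k|)$ for $0 < |k| \leq M/2$.
\end{proof}

\subsection{Choice of the resolution}

The {\sl resolution} of $S$ is the least power of two $T \leq M$ with
$Q_S(T) \leq \eps$; if there is none, it is $T = M$.  Since $Q_S(1) = 1$ and
$Q_S(2T) \geq Q_S(T)/2$, the resolution always satisfies $Q_S(T) > \eps/2$.  Thus
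the gap in Lemma~\ref{lm:smoothing} is at most $15\eps$, while $S$ is still
concentrated enough to force relations among the phases.

\begin{lemma} \label{lm:relations} \rm
Let $T$ be the resolution of $S$.  For every $I \subseteq [n]$ and
$\eta \in (0,1]$ there is a set ${\cal A} \subseteq \{0,1\}^I$ such that
$\PP( (X_i)_{i \in I} \in {\cal A} ) > \eps\eta/4$ and
\[
\tor{ \, \sum_{i \in I} (x_i - x_i') \, a_i(k) \, } \, \leq \, \eta, \epc
\forall \, x, x' \in {\cal A} \mbox{ and } k \in [T].
\]
\end{lemma}

\begin{proof}
Divide an interval that attains $Q_S(T)$ into $\lceil 1/\eta \rceil \leq 2/\eta$
equal parts.  One part contains $S/M$ with probability greater than $\eps\eta/4$.
This remains true conditionally on some value of $(X_i)_{i \notin I}$.  Fix that
value, and let ${\cal A}$ consist of the outcomes on $I$ that put $S/M$ in the
chosen part.  For $x,x' \in {\cal A}$, the displayed sum is congruent modulo 1 to
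$k \sum_{i \in I} (x_i - x_i') w_i/M$, which has modulus at most
$k\eta/T \leq \eta$.
\end{proof}

\section{The Metric Entropy of Weighted Bernoulli Sums} \label{sec:entropy}

We will attach to each sum a short description that determines $\varphi_S$
approximately on $[T]$, where $T$ is the resolution.  The parameters of the
construction are collected here.

\gap

\noindent\fbox{\parbox{6.3in}{
\begin{center}
{\bf Parameters for the upper bound}
\end{center}
$\bullet$ $\nu \triangleq \max\left\{ 10, \, \left\lceil
\sqrt{ \log ( n \log M/(\gamma\eps) ) } \, \right\rceil \right\}$ and
$\delta \triangleq 2^{-\nu^2}$, so that $\delta \leq \gamma\eps/(n \log M)$;

\gap

$\bullet$ $R \triangleq \nu^2/\gamma$, \ $d \triangleq 5\nu$, \
$K \triangleq \lceil 4^{\nu+1}/\gamma \rceil$, \ and \ $\tau \triangleq 1/(2Kd)$;

\gap

$\bullet$ $\rho(k) \triangleq \sum_{i=1}^n a_i(k)^2$; by (\ref{eq:modulus}),
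$\rho(k) > R$ implies $| \varphi_S(k) | \leq \delta$.
}}

\subsection{The effective support and its large phases}

We first describe the frequencies at which $\varphi_S$ may be non-negligible.

\begin{lemma} \label{lm:support} \rm
There is a set $\Lambda \subseteq [T]$, determined by $T$ and $O(\log M)$ residues
modulo $M$, such that
\[
\{ \, k \in [T] \mid \rho(k) \leq R \, \} \, \subseteq \, \Lambda \, \subseteq \,
\{ \, k \in [T] \mid \rho(k) \leq 5R \, \}.
\]
\end{lemma}

\begin{proof}
Let $z_1, \cdots, z_n$ be independent, each the difference of two independent
Poisson variables of mean $1/(40R)$, and let $v \triangleq \sum_i z_i w_i$.  Then
\[
\EE[ \, \cos( 2\pi k v/M ) \, ] \, = \, \exp\left( -\frac{1}{20R} \sum_{i=1}^n
\big( 1 - \cos 2\pi a_i(k) \big) \right).
\]
For $|a| \leq 1/2$ we have $8a^2 \leq 1 - \cos 2\pi a \leq 20a^2$.  So the
expectation is at least $\exp(-1) > 0.36$ if $\rho(k) \leq R$, and at most
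$\exp(-2) < 0.14$ if $\rho(k) \geq 5R$.  By Hoeffding's inequality and a union
bound, there are $O(\log M)$ realizations of $v$ whose empirical average of
$\cos(2\pi kv/M)$ is within $0.1$ of the expectation for all $k \in [T]$.  Let
$\Lambda$ be the set where this average is at least $1/4$.
\end{proof}

At a single frequency in $\Lambda$, at most $5R/\tau^2$ phases exceed $\tau$ in
modulus.  The next lemma shows that a comparable bound holds for all of $\Lambda$
at once.

\begin{lemma} \label{lm:large} \rm
The set $E_1 \triangleq \{ \, i \mid | a_i(k) | > \tau \mbox{ for some }
k \in \Lambda \, \}$ has at most $\gamma^{-O(1)} 2^{O(\nu)}$ elements.
\end{lemma}

\begin{proof}
Let $s \triangleq \lceil \gamma^{-1} \ln( 16/(\eps\tau) ) \rceil = O(\nu^2/\gamma)$.
For each $i \in E_1$ choose $k_i \in \Lambda$ with $| a_i(k_i) | > \tau$.  Draw an
arc from $i$ to $j \in E_1 \setminus \{i\}$ if $| a_j(k_i) | > \tau/(2s)$.  Since
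$\rho(k_i) \leq 5R$, every out-degree is at most $20Rs^2/\tau^2$.  The underlying
graph therefore has average degree at most $40Rs^2/\tau^2$.  If
$| E_1 | \geq s \, ( 40Rs^2/\tau^2 + 1 )$, then Tur\'an's theorem gives a set $I$ of
$s$ vertices that spans no arc.

Apply Lemma~\ref{lm:relations} to $I$ with $\eta = \tau/4$.  If
$x,x' \in \{0,1\}^I$ differ in coordinate $i$, then
\[
\tor{ \, \sum_{j \in I} (x_j - x_j') \, a_j(k_i) \, } \, \geq \,
\tau - (s-1) \, \frac{\tau}{2s} \, > \, \eta .
\]
So ${\cal A}$ has only one element, and its probability is at most
$(1-\gamma)^s \leq \eps\tau/16 = \eps\eta/4$.  This contradicts
Lemma~\ref{lm:relations}.  Hence $| E_1 | < s \, ( 40Rs^2/\tau^2 + 1 )$.
\end{proof}

\subsection{Concentration implies low rank}

We now regard each $a_i$ as a vector in $\mathbb{R}^{\Lambda}$ with the maximum
norm.  A sequence of indices is {\sl free} if each of its vectors $a_i$ has
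distance greater than $\delta$ from the linear span of the preceding ones.

\begin{lemma} \label{lm:rank} \rm
There are a set $E \subseteq [n]$ with $|E| \leq \gamma^{-O(1)} 2^{O(\nu)}$ and a
set $B \subseteq [n]$ with $|B| < d$ such that, for every $i \notin E$,
\[
\| a_i \|_{\infty} \, \leq \, \tau \epc \mbox{and} \epc
{\rm dist}\big( \, a_i, \, {\rm span} \{ a_b \mid b \in B \} \, \big) \, \leq \, \delta .
\]
\end{lemma}

\begin{proof}
We claim that $[n] \setminus E_1$ does not contain $K$ disjoint free sequences of
length $d$.  Granting this, let $E$ be the union of $E_1$ and a maximal disjoint
family of such sequences, so that $|E| \leq |E_1| + Kd$.  A maximal free sequence
$B$ in $[n] \setminus E$ then has the stated properties.

To prove the claim, suppose that $I$ is the union of $K$ such sequences.  Apply
Lemma~\ref{lm:relations} to $I$ with $\eta = \delta/(5Kd)$.  Fix $x^0 \in {\cal A}$
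and put $V(x) \triangleq \sum_{i \in I} (x_i - x_i^0) \, a_i$.  Every coordinate of
$V(x)$ has modulus at most $Kd\tau = 1/2$, so this modulus equals its distance to
the integers.  Consequently,
\begin{equation} \label{eq:small V}
\| V(x) \|_{\infty} \, \leq \, \eta, \epc \forall \, x \in {\cal A}.
\end{equation}
For each $i \in I$, the Hahn--Banach theorem provides a linear functional $f_i$ of
norm one that vanishes on the predecessors of $a_i$ in its own sequence and
satisfies $f_i(a_i) > \delta$.  Let $f \triangleq \delta^{-1} \sum_{i \in I} g_i f_i$,
where the $g_i$ are independent standard normal variables.  For every $x$,
\[
\EE_g[ \, \chi( f(V(x)) ) \, ] \, = \, \exp\Big( -2\pi^2 \delta^{-2}
\sum_{i \in I} f_i(V(x))^2 \Big) \, > \, 0,
\]
and by (\ref{eq:small V}) this quantity is at least $1/3$ for $x \in {\cal A}$.  We
average over $x = (X_i)_{i \in I}$ and apply (\ref{eq:modulus}), followed by
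H\"older's inequality over the $K$ sequences $I_1, \cdots, I_K$.  This gives
\begin{equation} \label{eq:holder}
\frac{\eps\eta}{12} \, \leq \,
\EE_g\Big[ \exp\Big( -4\gamma \sum_{i \in I} \tor{f(a_i)}^2 \Big) \Big] \, \leq \,
\prod_{l=1}^K \left( \EE_g\Big[ \exp\Big( -4\gamma K \sum_{i \in I_l}
\tor{f(a_i)}^2 \Big) \Big] \right)^{1/K} .
\end{equation}
Let $i$ be the last index of $I_l$, and condition on all $g_j$ with $j \neq i$.
The values of $f$ at the earlier vectors of $I_l$ are then fixed, while $f(a_i)$ is
normal with standard deviation greater than 1.  Its density modulo 1 is at most 2.
Hence the factor belonging to $i$ has conditional expectation at most
\[
2 \int_{\mathbb{R}} \exp( -4\gamma K u^2 ) \, du \, = \, \sqrt{ \pi/(\gamma K) }
\, \leq \, 2^{-\nu}.
\]
Removing the indices of $I_l$ one at a time from the end, we find that the
right-hand side of (\ref{eq:holder}) is at most $2^{-\nu d} = \delta^5$.  On the
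other hand, $\eps \geq \delta$ and $K \leq 2^{2\nu+3}/\delta$.  As $\nu \geq 10$,
\[
\frac{\eps\eta}{12} \, = \, \frac{\eps\delta}{60Kd} \, \geq \,
\frac{\delta^3}{300 \, \nu \, 2^{2\nu+3}} \, \geq \, \delta^4 ,
\]
which is a contradiction.
\end{proof}

\subsection{The sparse cover}

The choice of $\nu$ balances two effects.  Setting aside $2^{O(\nu)}$ items leaves
phases of rank $O(\nu)$ and size $2^{-\Omega(\nu)}$.  A Taylor expansion of degree
$\nu$ in such phases is accurate to $2^{-\nu^2}$, and it has only $2^{O(\nu)}$
coefficients.

\begin{theorem} \label{th:cover} \rm
For $N \geq 2$, the class ${\cal S}(n,N)$ is a union of at most
$2^{{\cal H}(n,N,\eps)}$ sets of Kolmogorov diameter at most $\eps$, where
\[
{\cal H}(n,N,\eps) \, \triangleq \, \gamma^{-C} \, 2^{\, C \sqrt{\log(n/\eps)}} \,
( \log N )^3 .
\]
\end{theorem}

\begin{proof}
Take $T$, $\Lambda$, $E$, and $B$ as above.  For complex $a$ with $|a| \leq 1/20$ we
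have $| \chi(a) - 1 | < 0.4$.  So $h_i(a) \triangleq \ln( 1 - p_i + p_i\chi(a) )$ is
holomorphic and bounded by 1 on this disc.  For $k \in \Lambda$,
\begin{equation} \label{eq:factor}
\varphi_S(k) \, = \, \exp( \Psi(k) ) \prod_{i \in E}
\big( 1 - p_i + p_i \chi( k w_i/M ) \big), \epc \mbox{where} \epc
\Psi(k) \, \triangleq \, \sum_{i \notin E} h_i( a_i(k) ).
\end{equation}
Here $| \Psi(k) | \leq n$ and ${\rm Re} \, \Psi(k) \leq 0$.

For $i \notin E$ choose $\widetilde{a}_i \in {\rm span} \{ a_b \mid b \in B \}$
within distance $\delta$ of $a_i$, and let $\widetilde{h}_i$ be the Taylor
polynomial of $h_i$ of degree $\nu$ at zero.  Note that
$20(\tau + \delta) \leq 2^{-\nu}$.  On the disc $|a| \leq \tau + \delta$, Cauchy's
estimates give $| h_i' | \leq 40$ and
$| h_i - \widetilde{h}_i | \leq \sum_{j > \nu} 2^{-\nu j} \leq \delta$.  Hence the
function $P(k) \triangleq \sum_{i \notin E} \widetilde{h}_i( \widetilde{a}_i(k) )$ on
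$\Lambda$ satisfies
\[
\| \Psi - P \|_{\infty} \, \leq \, 41 \, n\delta \epc \mbox{and} \epc
\| P \|_{\infty} \, \leq \, 2n .
\]
Moreover, $P$ belongs to the space ${\cal V} \subseteq \mathbb{C}^{\Lambda}$ spanned
by the monomials of degree at most $\nu$ in the functions $a_b$, $b \in B$.  This
space is determined by $\Lambda$ and the weights $(w_b)_{b \in B}$, and its
dimension is at most $\binom{d+\nu}{\nu} \leq 2^{6\nu}$.  In each such space fix a
$\delta$-net of the ball of radius $2n$.  By comparison of volumes, the net can be
taken to have at most $(1 + 4n/\delta)^{2 \dim {\cal V}}$ points.

The {\sl signature} of $S$ consists of

\gap

(i) the resolution $T$ and the residues that determine $\Lambda$;

(ii) the list of pairs $( w_i, \lfloor p_i/\delta \rfloor )$ for $i \in E$;

(iii) the weights $w_b$ for $b \in B$; and

(iv) a point of the net within distance $\delta$ of $P$.

\gap

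Suppose that $S$ and $S'$ have the same signature.  For $k \in [T] \setminus \Lambda$,
both characteristic functions have modulus at most $\delta$.  For $k \in \Lambda$,
the products in (\ref{eq:factor}) differ by at most $2n\delta$, and the exponents
differ by at most $84n\delta$.  The exponential is 1-Lipschitz on the left
half-plane, so $| \varphi_S - \varphi_{S'} | \leq 86n\delta$ on $[T]$.  Since
$n\delta \leq \eps/\log M$, Lemma~\ref{lm:smoothing} and the choice of $T$ give
$\dK(S,S') = O(\eps)$.

The four parts of the signature take, respectively, $O(\log^2 M)$,
$O( (|E|+1) (\log M + \nu^2) )$, $O(d \log M)$, and $O(\nu^2 2^{6\nu})$ bits.  The total
is $\gamma^{-O(1)} 2^{O(\nu)} \log^2 M$.  Finally,
\[
\nu \, \leq \, 11 + \sqrt{\log(n/\eps)} + \sqrt{\log(1/\gamma)} + \sqrt{\log\log M},
\]
and $2^{O(\sqrt{\log u})} = O(u)$ for $u \geq 1$.  The theorem follows on dividing
$\eps$ by a constant.
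\end{proof}

\subsection{A matching family of sums}

The lower bound stores bits in the mixed moments of the digits of a sum.  Let
$r \geq 4$ be even.  There are $n \triangleq 4^r$ items, indexed by the pairs
$(v,b) \in \{0,1\}^r \times \{0,1\}^r$, and all $p_i$ equal $1/2$.  Fix a bijection
$\iota : [r] \times \{0,1\}^2 \to \{ 0, \cdots, 4r-1 \}$, and put
\[
w_{v,b} \, \triangleq \, \sum_{j=1}^r (n+1)^{\iota(j,v_j,b_j)}, \epc
N \, \triangleq \, (n+1)^{4r} - 1, \epc \Gamma \, \triangleq \, N n^r = 2^{O(r^2)} .
\]
For a set $F$ of items let $S_F \triangleq \sum_{(v,b) \in F} w_{v,b} X_{v,b} \leq N$.
No carries occur in base $n+1$.  So the digit $Z_{j,\alpha,\beta}$ of $S_F$ in
position $\iota(j,\alpha,\beta)$ is the sum of the $X_{v,b}$ over those $(v,b) \in F$
with $(v_j,b_j) = (\alpha,\beta)$.  For nonempty $A \subseteq [r]$ define
\[
m_A^F(v,b) \, \triangleq \, \EE\Big[ \, \prod_{j \in A} Z_{j,v_j,b_j} \, \Big].
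\]
Each such moment is an integer multiple of $2^{-r}$.  By (\ref{eq:parts}), it equals
$\sum_{t=1}^N e_t \, \PP(S_F \geq t)$ with integer coefficients that do not depend on
$F$ and satisfy $\sum_t |e_t| \leq \Gamma$.  For a string $y = (y_v)_{v \in \{0,1\}^r}$
of $2^r$ bits, let
\[
F(y) \, \triangleq \, \{ \, (v,b) \mid y_v + b_1 + \cdots + b_r \mbox{ is odd} \, \}.
\]

\begin{proposition} \label{pr:family} \rm
There are rational numbers $m_1^*, \cdots, m_r^*$ and $\kappa$, depending only on $r$,
with $|\kappa| \geq 2^{-r}$, for which the following statements hold.

\gap

(a) Every set $F = F(y)$ satisfies
\begin{equation} \label{eq:balanced}
m_A^F(v,b) \, = \, m_{|A|}^* \epc \mbox{for all $(v,b)$ and all nonempty
$A \subsetneq [r]$}.
\end{equation}

(b) Every set $F$ that satisfies (\ref{eq:balanced}) has
$m_{[r]}^F(v,b) = m_r^* + \kappa \, {\bf 1}_F(v,b)$ for all $(v,b)$.

\gap

(c) The $2^{2^r}$ sums $S_{F(y)}$ have a common mean and a common variance, and their
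pairwise Kolmogorov distances are at least $2^{-r}/\Gamma$.
\end{proposition}

\begin{proof}
Let $\kappa_j$ be the $j$th cumulant of a fair Bernoulli variable.  By independence
and multilinearity, the joint cumulant of $( Z_{j,v_j,b_j} )_{j \in A}$ is
$\kappa_{|A|}$ times the number of items of $F$ that agree with $(v,b)$ in the
positions in $A$.  If $F = F(y)$ and $A \neq [r]$, this number is $4^{r-|A|}/2$,
because at least one bit of $b$ is free.  Moments are polynomials in cumulants, so
(a) follows.

Conversely, the equations (\ref{eq:balanced}) determine the joint cumulants for all
$A \neq [r]$.  In the expansion of $m_{[r]}^F(v,b)$ as a sum over the partitions of
$[r]$, they therefore fix every term except that of the one-block partition, which
is $\kappa_r {\bf 1}_F(v,b)$.  This proves (b) with $\kappa = \kappa_r$.  The cumulant
generating function is $u/2 + \ln \cosh(u/2)$, so $\kappa_r \neq 0$ for even $r$.
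Since ${\bf 1}_{F(y)}(v,0) = y_v$, the number $\kappa$ is a difference of two of the
moments, and thus $|\kappa| \geq 2^{-r}$.

If $y_v \neq y_v'$, the moments $m_{[r]}(v,0)$ of the two sums differ by $|\kappa|$,
which gives the distance in (c).  The mean and the variance depend only on the above
counts for $|A| \leq 2$, and these do not depend on $y$.
\end{proof}

We can now state the entropy in a form that involves neither $n$ nor $N$.  Let
${\cal R}$ be the class of laws of all finite sums $\sum_i w_i (2X_i - 1)$ with fair
$X_i$ and real weights satisfying $\sum_i w_i^2 = 1$.  The L\'evy distance between
distribution functions $\Phi$ and $\Phi'$ is the infimum of those $\eta > 0$ for which
$\Phi(t-\eta) - \eta \leq \Phi'(t) \leq \Phi(t+\eta) + \eta$ for all $t$.  It is at most
$\dK$ and is subadditive under convolution.  We also recall the Berry--Esseen theorem
\cite[Chapter~V]{Petrov}: a sum of independent variables with variance $\sigma^2$, each
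within $\beta$ of its mean, is at Kolmogorov distance $O(\beta/\sigma)$ from the normal
law with the same mean and variance.

\begin{theorem} \label{th:rademacher} \rm
For all sufficiently small $\eps$, the metric entropy of ${\cal R}$ at scale $\eps$ in
the L\'evy metric lies between $2^{\, c\sqrt{\log(1/\eps)}}$ and
$2^{\, C\sqrt{\log(1/\eps)}}$.
\end{theorem}

\begin{proof}
We may take $w \geq 0$.  At most $n \triangleq \lceil \eps^{-6} \rceil$ weights exceed
$\eps^3$.  Let $\sigma^2$ be the variance of the sum of the other terms.  That sum is
within L\'evy distance $O(\eps)$ of the centered normal law of variance $\sigma^2$, by the
Berry--Esseen theorem if $\sigma \geq \eps^2$ and by Chebyshev's inequality otherwise.
At a further cost $O(\eps)$, round $\sigma$ down to a multiple of $\eps^2$, and round each
large weight down to $u_i \eps/n$ with $u_i$ an integer.  The law of $S_u$ belongs to
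${\cal S}(n, \lceil n^2/\eps \rceil)$.  The rounded $\sigma$, the integer $\sum_i u_i$, and a
set from Theorem~\ref{th:cover} containing the law of $S_u$ together determine the
original law within $O(\eps)$.  This proves the upper bound.

For the lower bound, center and normalize the sums in Proposition~\ref{pr:family}(c).  We
obtain $2^{2^r}$ laws in ${\cal R}$ supported on one arithmetic progression, whose step is
at least $2/N$.  For two such laws, a L\'evy distance smaller than the step equals the
Kolmogorov distance.  So their pairwise L\'evy distances are at least $2^{-O(r^2)}$, which
exceeds $2\eps$ for an even $r$ of order $\sqrt{\log(1/\eps)}$.
\end{proof}

\section{Integer Weights: Dynamic Programming with Trimming} \label{sec:integer}

The algorithm for (\ref{eq:program}) is the familiar trimming of a list of partial
solutions, as in \cite{IK}, carried out in the Kolmogorov metric.  It never computes a
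signature.  Theorem~\ref{th:cover} is needed only to bound the length of the lists.

\gap

\noindent\rule{\textwidth}{1pt}

\noindent\textbf{The Trimming Algorithm}

\vspace{-0.08in}

\noindent\rule{\textwidth}{1pt}

\begin{algorithmic}[1]
\STATE \textbf{Initialization:} let ${\cal L}_0$ consist of the empty vector.
\FOR{$i = 1, \cdots, n$}
\STATE scan the vectors $x \in {\cal L}_{i-1} \times W_i$ in order of nondecreasing cost,
and put $x$ in ${\cal L}_i$ if $\dK(S_x,S_y) > \eps/n$ for every $y$ already in ${\cal L}_i$;
\ENDFOR
\STATE return a cheapest vector in ${\cal L}_n$ that violates each constraint by at most
$\eps$; if there is none, report infeasibility.
\end{algorithmic}

\noindent\rule{\textwidth}{1pt}

\begin{theorem} \label{th:dp} \rm
Under ({\bf B}), the following two statements hold.

\gap

(a) For every $i$ and every $x \in W_1 \times \cdots \times W_i$, there is $y \in {\cal L}_i$
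of no greater cost with $\dK(S_x,S_y) \leq i\eps/n$.

\gap

(b) The algorithm solves (\ref{eq:program}) to accuracy $\eps$.  Its running time is a
polynomial in the input length multiplied by
$\exp\big( \gamma^{-O(1)} \, 2^{O(\sqrt{\log(n/\eps)})} \log^3 N \big)$.
\end{theorem}

\begin{proof}
(a) By induction, replace the first $i-1$ coordinates of $x$ by a vector of
${\cal L}_{i-1}$.  This changes the law by at most $(i-1)\eps/n$ and does not raise the cost.
The resulting vector is either kept, or is within $\eps/n$ of a kept vector that was scanned
earlier.

(b) Apply (a) to an optimal vector, if there is one.  Its representative in ${\cal L}_n$
costs no more and violates each constraint by at most $\eps$, which proves correctness.  The
laws represented in ${\cal L}_i$ belong to ${\cal S}(n,N)$ and are pairwise more than $\eps/n$
apart.  Hence $| {\cal L}_i | \leq 2^{{\cal H}(n,N,\eps/n)}$ by Theorem~\ref{th:cover}.  Each law
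is stored exactly as $N+1$ rational numbers of polynomial length, and the time bound follows.
\end{proof}

For fixed $\gamma$, the last factor is $\exp( 2^{O(\sqrt{\log(nN/\eps)})} )$.  We next show
that no algorithm is substantially faster.  We use the ETH \cite{IP} in the form that 3-SAT
with $V$ variables cannot be decided deterministically in time $2^{o(V)}$.

\begin{theorem} \label{th:hard} \rm
Under the ETH, there is $c > 0$ such that no deterministic algorithm solves
(\ref{eq:program}) to accuracy $\eps$ in time $\exp( 2^{\, c\sqrt{\log(nN/\eps)}} )$ times a
polynomial in the input length.  This holds even when all $p_i = 1/2$, all costs are zero,
and each $W_i$ has two elements.
\end{theorem}

\begin{proof}
Given a formula with $V$ variables, choose an even $r \geq 4$ with $V \leq 2^r = O(V)$, and
label the variables by distinct strings $v \in \{0,1\}^r$.  Use the items of
Proposition~\ref{pr:family} with $W_{v,b} = \{ 0, w_{v,b} \}$, so that a decision is a set $F$.
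Impose each equation in (\ref{eq:balanced}) as two inequalities.  Put
\[
y_v(F) \, \triangleq \, \big( \, m_{[r]}^F(v,0) - m_r^* \, \big)/\kappa .
\]
For each clause, require that the values $y_v(F)$ or $1 - y_v(F)$ of its literals add up to at
least 1.  All these are affine chance constraints, and dividing them by $3 \cdot 2^r \Gamma$
gives the scaling in (\ref{eq:program}).  Let $\eps \triangleq 1/(6 \cdot 4^r \Gamma)$.  The
instance is constructed in time $2^{O(r^2)}$, and $\log(nN/\eps) = O(r^2)$.

If $y$ satisfies the formula, then $F(y)$ is feasible by Proposition~\ref{pr:family}.
Conversely, suppose that $F$ violates each scaled constraint by at most $\eps$, and hence each
unscaled constraint by at most $2^{-r-1}$.  Both sides of (\ref{eq:balanced}) are multiples of
$2^{-r}$, so these equations hold exactly.  By Proposition~\ref{pr:family}(b), every $y_v(F)$ is
0 or 1.  The clause inequalities then hold exactly as well, and the formula is satisfiable.
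For a sufficiently small $c$, an algorithm as in the statement would thus decide the formula in
time $\exp( 2^{r/2} + O(r^2) ) = 2^{O(\sqrt{V})}$.
\end{proof}

\section{Real Weights: Storage Allocation at the Exact Threshold} \label{sec:real}

Two obstacles prevent a direct application of Theorem~\ref{th:dp} to (\ref{eq:storage}):

\gap

(a) an arbitrarily small change of the weights can move a large atom below the threshold, so
the weights cannot simply be rounded to a grid; and

\gap

(b) the bound in Theorem~\ref{th:dp} is not polynomial in $n$.

\gap

\noindent We remove them in this order.

\subsection{Rounding without relaxation}

We write the pair of weights and threshold as a positive combination of short integer vectors,
{\sl each} of which is almost as good as the pair itself.  A homogeneous linear inequality that
holds for the pair, such as the budget constraint, must then hold for one of these vectors.  For
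the uniform distribution and without such a constraint, approximations by integer weights of
comparable size were obtained in \cite{DDFS}.  Put
\begin{equation} \label{eq:height}
k \triangleq \lceil \gamma^{-1} \ln(1/\eps) \rceil, \epc
D \triangleq 2(n+1)^2(k+2), \epc
N_*(n) \triangleq 2(n+1) D^{k+1} \big( 2(n+1) D^k \big)^k ,
\end{equation}
and let $\alpha \triangleq 1/(2n+2)$ and $\varrho \triangleq D^{-k-1}$.  Note that
$(1-\gamma)^k \leq \eps$ and $\log N_*(n) = O(k^2 \log D)$.

\begin{lemma} \label{lm:dirichlet} \rm
Let $(w,t) \in \mathbb{R}^{n+1}$ satisfy $\PP( | S_w - t | \leq \varrho ) > \eps$.  Then there is a
positive integer $q \leq D^k$ such that every coordinate of $q \, (w,t)$ is within $\alpha$ of an
integer.
\end{lemma}

\begin{proof}
Let $I \subseteq [n]$ be maximal with the property that every nontrivial combination of
$(w_i)_{i \in I}$ with coefficients in $\{0,\pm1\}$ has modulus greater than $2\varrho$.  Given
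$(X_i)_{i \notin I}$, at most one outcome on $I$ satisfies $| S_w - t | \leq \varrho$.  So
$(1-\gamma)^{|I|} > \eps$, and thus $|I| < k$.  By maximality, each $w_i$ is within $2\varrho$ of a
$\{0,\pm1\}$-combination of the weights in $I$.  Dirichlet's theorem gives $q \leq D^k$ with
$\tor{qw_i} \leq 1/D$ for all $i \in I$.  Since $q\varrho \leq 1/D$, it follows that
$\tor{qw_i} \leq (k+2)/D$ for all $i \in [n]$.  Finally, $t$ is within $\varrho$ of a subset sum of
the weights, so $\tor{qt} \leq (n+1)(k+2)/D = \alpha$.
\end{proof}

\begin{proposition} \label{pr:rounding} \rm
Every nonzero $(w,t) \in \mathbb{R}^n_+ \times \mathbb{R}$ is a positive combination of finitely
many nonzero vectors $(u,s) \in \mathbb{Z}^n_+ \times \mathbb{Z}$ with entries of modulus at most
$N_*(n)$, each of which satisfies

\gap

(i) $\PP( S_u \geq s ) \geq \PP( S_w \geq t ) - \eps$; and

\gap

(ii) $u_i = u_j$ whenever $w_i = w_j$.
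\end{proposition}

\begin{proof}
Write $\widehat{X} \triangleq (X_1, \cdots, X_n, -1)$ and $y^0 \triangleq (w,t)/\| (w,t) \|_{\infty}$.
Given $y^j$, stop if $j = k$, or if $y^j = 0$, or if
$\PP( | y^j \cdot \widehat{X} | \leq \varrho ) \leq \eps$.  Otherwise Lemma~\ref{lm:dirichlet} gives
\[
q_j \, y^j \, = \, z^j + \beta_j \, y^{j+1}, \epc 1 \leq q_j \leq D^k, \epc
0 \leq \beta_j \leq \alpha,
\]
where $z^j$ is the integer vector nearest to $q_j y^j$, and $\| y^{j+1} \|_{\infty} = 1$ if
$\beta_j > 0$, while $y^{j+1} \triangleq 0$ if $\beta_j = 0$.  Let $l \leq k$ be the index at which
we stop.  A coordinate in which $y^j$ has modulus one is nonzero in $z^j$ and zero in all later
vectors.  Hence $z^0, \cdots, z^{l-1}$ are linearly independent.

Let $\Delta \triangleq (n+1)/\varrho$, and define finite sets by
\[
\begin{array}{lll}
{\cal G}_l & \triangleq & \big\{ \, \lfloor \Delta y^l + \omega {\bf 1} \rfloor/\Delta \ \big| \
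0 \leq \omega < 1 \, \big\}, \\ [0.08in]
{\cal G}_j & \triangleq & \{ \, z^j/q_j \, \} \, \cup \, \big\{ \, (z^j + \alpha g)/q_j \ \big| \
g \in {\cal G}_{j+1} \, \big\}, \epc j < l,
\end{array}
\]
where the floor is taken in each coordinate.  Averaging over $\omega$ shows that $y^l$ lies in the
convex hull of ${\cal G}_l$.  By backward induction, $y^j$ lies in the convex hull of ${\cal G}_j$, and
the members of ${\cal G}_j$ have maximum norm at most 2.  A coordinate that vanishes in $y^j$ vanishes
throughout ${\cal G}_j$.  It follows that the members of ${\cal G}_0$ agree with $y^0$ in a coordinate of
modulus one, so they are nonzero.  They have the common denominator
$\Delta \prod_{j < l} (q_j/\alpha) \leq N_*(n)/2$.  Clearing it gives the vectors $(u,s)$.

It remains to compare signs.  Let $\xi$ be an integer vector with $\| \xi \|_1 \leq n+1$, and suppose
that $y^j \cdot \xi \geq 0 > g \cdot \xi$ for some $g \in {\cal G}_j$ with $j < l$.  The integer
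$z^j \cdot \xi$ is at least $-\alpha(n+1) = -1/2$, so it is nonnegative.  Hence
$g = (z^j + \alpha g')/q_j$ with $g' \in {\cal G}_{j+1}$.  As $| \alpha g' \cdot \xi | \leq 1$, we must have
$z^j \cdot \xi = 0$, and therefore $y^{j+1} \cdot \xi \geq 0 > g' \cdot \xi$.  Consequently, if
$y^0 \cdot \xi \geq 0 > g \cdot \xi$ for some $g \in {\cal G}_0$, then
\begin{equation} \label{eq:signs}
z^0 \cdot \xi = \cdots = z^{l-1} \cdot \xi = 0 \epc \mbox{and} \epc
y^l \cdot \xi \, \geq \, 0 \, > \, g'' \cdot \xi \ \mbox{ for some } g'' \in {\cal G}_l .
\end{equation}
The rounding in ${\cal G}_l$ applies one nondecreasing function, which fixes zero, to every coordinate.
So (\ref{eq:signs}) is impossible when $\xi$ is a standard basis vector or the difference of two such
vectors.  This proves $u \geq 0$ and (ii).

For $\xi = \widehat{X}$, condition (\ref{eq:signs}) implies $y^l \neq 0$ and
$| y^l \cdot \widehat{X} | \leq (n+1)/\Delta = \varrho$.  If $l < k$, this has probability at most $\eps$ by
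the stopping rule.  If $l = k$, the $k$ independent equations in (\ref{eq:signs}) are either inconsistent or
determine $k$ of the $X_i$ from the others.  They therefore hold with probability at most
$(1-\gamma)^k \leq \eps$.  This proves (i).
\end{proof}

\subsection{Approximation of the tail}

From now on $1/\eps$ is an integer.  Put $Y_i \triangleq X_i - \theta$, with mean
$\mu_i \triangleq p_i - \theta$ and variance $s_i^2 \triangleq p_i(1-p_i) \geq \gamma/2$.  Scaling a vector up
to the full budget does not lower its value in (\ref{eq:storage}).  So the optimal value is
\[
{\rm OPT} \, = \, \max\{ \, \PP( w \cdot Y \geq 0 ) \mid w \in \mathbb{R}^n_+, \ w \neq 0 \, \},
\]
and we may work with unnormalized vectors.  An {\sl $h$-tail} is a vector $v \in [0,\eps]^n$ with
$v_1 = \cdots = v_h = 0$.

\begin{lemma} \label{lm:tail} \rm
In time polynomial in the input length and $1/\eps$, one can either certify that no $h$-tail $v$ has
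${\rm Var}(v \cdot Y) = 1$, or find a rational $h$-tail $v^h$ with $| {\rm Var}(v^h \cdot Y) - 1 | \leq \eps$ such
that $v^h \cdot \mu \geq v \cdot \mu - \eps$ for every $h$-tail $v$ with ${\rm Var}(v \cdot Y) = 1$.
\end{lemma}

\begin{proof}
Let $\eta \triangleq \eps/(2n)$.  Maximize $v \cdot \mu$ over the $h$-tails whose entries are multiples of $\eta$
and which satisfy $1 - \eps \leq \eta \sum_i \lfloor v_i^2 s_i^2/\eta \rfloor \leq 1$.  Dynamic programming over
the partial sums of the integers $\lfloor v_i^2 s_i^2/\eta \rfloor$ does this in polynomial time.  Every feasible
vector has variance within $\eps$ of 1.  If an $h$-tail of variance 1 is rounded down to the grid, each
$v_i^2 s_i^2$ decreases by at most $\eta$.  The rounded vector is therefore feasible, and its mean has changed by
at most $n\eta \leq \eps$.
\end{proof}

We represent the whole tail by a fixed number of coins.  Let $U$ be the sum of $m \triangleq \eps^{-2}$ fair
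Bernoulli variables that are independent of each other and of the $X_i$.  When $v^h$ exists, put
$b_h \triangleq ( 1/\eps - v^h \cdot \mu )/(2\eps)$.  Then $2\eps(U - b_h)$ has mean $v^h \cdot \mu$ and
variance 1.  By the Berry--Esseen theorem, for all real $t$,
\begin{equation} \label{eq:tail}
\begin{array}{rll}
\PP( v^h \cdot Y \geq t ) & = & \PP( \, 2\eps(U - b_h) \geq t \, ) + O(\eps), \\ [0.05in]
\PP( v \cdot Y \geq t ) & \leq & \PP( \, 2\eps(U - b_h) \geq t \, ) + O(\eps)
\epc \mbox{for every $h$-tail $v$ of variance 1}.
\end{array}
\end{equation}
When $v^h$ does not exist, we set $v^h \triangleq 0$ and $b_h \triangleq 0$.

\subsection{The algorithm and its analysis}

Let $H_0 \triangleq \lceil 8\gamma^{-1}\eps^{-3} \rceil$, $H \triangleq \min(2H_0,n)$, and
$N_* \triangleq N_*(H+m)$, as defined in (\ref{eq:height}).

\gap

\noindent\rule{\textwidth}{1pt}

\noindent\textbf{The Allocation Algorithm}

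\vspace{-0.08in}

\noindent\rule{\textwidth}{1pt}

\begin{algorithmic}[1]
\STATE \textbf{Initialization:} order the items so that $p_1 \geq \cdots \geq p_n$.  Let
$\mu_i^+ \triangleq \max(\mu_i,0)$ and $A \triangleq \sum_i (\mu_i^+/s_i)^2$.  If $A \geq 1/\eps$, return
$( \mu_i^+/s_i^2 )_{i=1}^n$.
\STATE Compute the lists ${\cal L}_0, \cdots, {\cal L}_H$ of the Trimming Algorithm for the first $H$ items, with
$W_i = \{ 0, \cdots, N_* \}$ and $c_i(x_i) = x_i$.  Compute $v^0, \cdots, v^H$.
\STATE A candidate is a triple $(h,u,\ell)$ with $0 \leq h \leq H$, $u \in {\cal L}_h$,
$\ell \in \{ 0, \cdots, N_* \}$, $(u,\ell) \neq 0$, and $\ell = 0$ if $v^h = 0$.  Compute its score
$\PP( \, S_u + \ell U \geq \theta \| u \|_1 + \ell b_h \, )$.
\STATE Return $(u,0) + \ell v^h/(2\eps)$ for a candidate of highest score; if there is no candidate, return the
first standard basis vector.
\end{algorithmic}

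\noindent\rule{\textwidth}{1pt}

\begin{theorem} \label{th:storage} \rm
Under ({\bf B}), with rational data, a feasible vector of (\ref{eq:storage}) of value at least ${\rm OPT} - \eps$
can be computed deterministically in time polynomial in the input length multiplied by
\[
\exp\big( \, \gamma^{-O(1)} \, 2^{\, O(\sqrt{\log(1/\eps)})} \, \big).
\]
\end{theorem}

\begin{proof}
It suffices to show that the Allocation Algorithm has error $O(\eps)$; its output is then normalized, and $\eps$ is
divided by a constant.  The time bound follows from Theorem~\ref{th:dp} and Lemma~\ref{lm:tail}, because $H + m$ is
polynomial in $1/(\gamma\eps)$ and $\log N_*$ is polynomial in $1/\gamma$ and $\log(1/\eps)$.

If $A \geq 1/\eps$, the returned vector $w$ makes the mean and the variance of $w \cdot Y$ both equal to $A$.  Its
value is at least $1 - \eps$ by Chebyshev's inequality.  Assume henceforth that $A < 1/\eps$.  By the first line of
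(\ref{eq:tail}), conditionally on $X_1, \cdots, X_h$, the score of a candidate is within $O(\eps)$ of the value of
the corresponding vector.  So we must show that either ${\rm OPT} = O(\eps)$ or some candidate has score at least
${\rm OPT} - O(\eps)$.

Let $w$ be optimal.  If $p_i \geq p_j$ and $w_i < w_j$, exchanging these two weights does not lower the value, since
$p_i(1-p_j) \geq p_j(1-p_i)$.  We may thus assume that $w_1 \geq \cdots \geq w_n$.  We claim that there are
$h \leq H$ and $\lambda \geq 0$, with $(w_1, \cdots, w_h, \lambda) \neq 0$ and with $\lambda = 0$ if $v^h = 0$, such that
\begin{equation} \label{eq:reduced}
\PP\Big( \, \sum_{i \leq h} w_i Y_i + \lambda (U - b_h) \, \geq \, 0 \, \Big) \, \geq \, {\rm OPT} - O(\eps).
\end{equation}
Let $\sigma_h$ be the standard deviation of $T_h \triangleq \sum_{i > h} w_i Y_i$.  There are three cases.

\gap

$\bullet$ If $\sigma_H = 0$, take $h = H$ and $\lambda = 0$.

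\gap

$\bullet$ Suppose that $\sigma_H > 0$ and $w_{h+1} \leq \eps\sigma_h$ for some $h \leq H$.  Then
$T_h/\sigma_h = v \cdot Y$ for an $h$-tail $v$ of variance 1.  The second line of (\ref{eq:tail}) gives
(\ref{eq:reduced}) with $\lambda = 2\eps\sigma_h$.

\gap

$\bullet$ Otherwise $H = 2H_0 < n$ and $w_{h+1} > \eps\sigma_h$ for all $h \leq H$.  Then
$\sigma_{h+1}^2 \leq (1 - \gamma\eps^2/2) \, \sigma_h^2$ for these $h$, so
$\sigma_H \leq \exp(-2/\eps) \, \sigma_{H_0}$ and
\[
w_{H_0} \, \geq \, w_{H_0+1} \, > \, \eps\sigma_{H_0} \, \geq \, \eps \exp(2/\eps) \, \sigma_H \, \geq \,
2\sigma_H/\sqrt{\eps}.
\]
By the Cauchy--Schwarz inequality, $\EE[T_H] \leq \sqrt{A} \, \sigma_H \leq \sigma_H/\sqrt{\eps}$.  Chebyshev's
inequality then gives $\PP( T_H > w_{H_0} ) \leq \eps$.  The Kolmogorov--Rogozin inequality
\cite[Chapter~III]{Petrov} states, in the present setting, that a sum with $H_0$ weights of size at least $w_{H_0}$
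falls in any interval of length $w_{H_0}$ with probability $O(1/\sqrt{\gamma H_0})$, which is $O(\eps)$.  Applying it to
$\sum_{i \leq H} w_i Y_i$ and the interval $[-w_{H_0},0]$ proves (\ref{eq:reduced}) with $h = H$ and $\lambda = 0$.

\gap

Now apply Proposition~\ref{pr:rounding} to the weights $w_1, \cdots, w_h$, the weight $\lambda$ on each of the $m$
coins of $U$, and the threshold $t = \theta \sum_{i \leq h} w_i + \lambda b_h$.  If $\lambda = 0$, omit the coins and
put $\ell = 0$ below.  By (ii), each vector produced has the form $(u, \ell, \cdots, \ell, s)$.  The linear function
$s - \theta \sum_i u_i - \ell b_h$ vanishes at the original vector, so it is nonnegative at one of the vectors produced.
For this vector, Theorem~\ref{th:dp}(a) supplies $u' \in {\cal L}_h$ with $\| u' \|_1 \leq \| u \|_1$ and
$\dK(S_u,S_{u'}) \leq \eps$.  Together with (i) and (\ref{eq:reduced}), this yields
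\[
s \, \geq \, \theta \| u' \|_1 + \ell b_h \epc \mbox{and} \epc
\PP( \, S_{u'} + \ell U \geq s \, ) \, \geq \, {\rm OPT} - O(\eps).
\]
If $(u',\ell) \neq 0$, then $(h,u',\ell)$ is a candidate with the required score.  If $(u',\ell) = 0$, then
$s \geq \theta \| u \|_1$ and $(u,s) \neq 0$ force $s > 0$.  The last probability is then zero, and
${\rm OPT} = O(\eps)$.
\end{proof}

In particular, for fixed $\gamma$ and any $\eps$ that is inverse polynomial in $n$, the non-polynomial factor in the
running time is $\exp( n^{o(1)} )$.  Thus, unless the ETH fails, approximating (\ref{eq:storage}) within such an error
is not NP-hard.

\section{Conclusions}

For success probabilities bounded away from zero and one, we have determined the metric entropy of weighted Bernoulli
sums and, under the ETH, the complexity of the program (\ref{eq:program}), in both cases up to the constant in front of
the square root of the logarithm.  The same cover makes the approximation scheme for storage allocation subexponential in
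$1/\eps$ without relaxing the threshold.  Two questions remain.  First, our hardness proof uses many constraints with
coefficients of both signs, so a single chance constraint, as in (\ref{eq:storage}), may admit a faster scheme.  Second,
Example~\ref{ex:gamma} shows that covers of this size do not exist for arbitrary success probabilities; a subexponential
scheme in that case would need a different argument.

\end{document}
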